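# Blocks of the smooth representations of a reductive $p$-adic group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a non-archimedean local field of residual characteristic $p$, and let $R$ be an algebra over $\overline{\mathbb Z}[1/p]$. We decompose the category of smooth $R$-representations of $G$ according to "endo-parameters", with no hypothesis on $p$, on the field or on the ramification of $G$. Each factor has the same shape as the depth zero factor: it consists of twisted representations of a category, finite modulo the centre, built from subgroups of the groups $G_x/G_{x,0+}$. We deduce a description of all the $\ell$-blocks of $G$ in terms of blocks of finite groups. We also prove that $G$ has only finitely many blocks up to equivalence.

**Contents.** 1. Introduction. 2. Lifting along a flat. 3. Simple data. 4. The residual category. 5. Finiteness. 6. Blocks.

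## 1. Introduction

**1.1.** Let $F$ be a non-archimedean local field, with residual characteristic $p$ and uniformizer $\varpi$. Let $G$ be the group of $F$-points of a connected reductive $F$-group. Put $\Lambda=\overline{\mathbb Z}[1/p]\subset\mathbb C$, and let $R$ be a commutative $\Lambda$-algebra. The main examples are $\Lambda$, $\mathbb C$, and $\overline{\mathbb Z}_\ell$ or $\overline{\mathbb F}_\ell$ for $\ell\neq p$. We write $\mathfrak R(G,R)$ for the category of smooth $R$-representations of $G$. A *block* is an indecomposable direct factor of this category.

The blocks for $R=\mathbb C$ were found by Bernstein [Be], and much of the harmonic analysis on $G$ and its twisted spaces rests on them. Lemaire [Le] developed twisted characters for arbitrary $F$ and $G$, and carried part of the theory over to coefficients of characteristic $\ell$ (loc. cit., appendix B). For such coefficients Bernstein's method fails, because cuspidal representations need not be projective. The aim of this article is to find the blocks of an arbitrary $G$, and to describe them.

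**1.2.** For general $G$, one knows how to split $\mathfrak R(G,R)$ by depth [V1, D1]. The depth zero part has been studied by Lanard [La] and by Dat and Lanard [DL]. In positive depth, the known results rely on explicit constructions of representations of pro-$p$ subgroups.

- For $\mathrm{GL}_n$ and its inner forms, the blocks are due to Vignéras [V2], Helm [H], and Sécherre and Stevens [SS]. Chinello [Ch] reduced them to depth zero.
- For classical groups with $p\ne2$, they are due to Helm, Kurinczuk, Skodlerack and Stevens [HKSS], who use the endo-parameters of [KSS].
- The most general result is that of Dat and Fintzen [DF]. It treats tamely ramified groups when $p$ is odd and prime to the order of the Weyl group, and identifies each $\Lambda$-block with a depth zero category of a twisted Levi subgroup.

Dat's functoriality principle for blocks [D2] suggests that some reduction to depth zero should always exist. The results above leave out, for instance, the symplectic groups over $\mathbb Q_2$ and the exceptional groups at small primes.

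**1.3.** Let $X$ be the reduced building of $G$, and let $K_{x,r}$ be the Moy–Prasad group usually denoted $G_{x,r+}$. A *datum of level $r$* is a triple $\mathfrak d=(M,E,\sigma)$. Here $M$ is a Levi subgroup, $E\subset X$ is an affine subspace directed by the split centre of $M$, and $\sigma$ is an irreducible representation of $M\cap K_{x,r}$, a group independent of $x\in E$. At each $x\in E$, the representation $\sigma$ has a canonical lift $\kappa_x(\mathfrak d)$ to $K_{x,r}$.

In 3.1 we single out the *simple* data by a recursion on the level. An *endo-parameter* is a $G$-conjugacy class $\Theta$ of simple data of level $0$. Let $\mathfrak R_\Theta(G,R)$ be the category of representations generated by their $\kappa_x(\mathfrak d)$-isotypic vectors, for $\mathfrak d\in\Theta$ and $x\in E$.

**Theorem A.** *We have $\mathfrak R(G,R)=\prod_\Theta\mathfrak R_\Theta(G,R)$.*

**1.4.** Let $\mathcal O$ be a category, and $\widetilde{\mathcal O}\to\mathcal O$ a central extension by $\Lambda^\times$. For an arrow $f:a\to b$ of $\mathcal O$, let $\mathsf U_f$ be the stabilizer of $f$ in $\mathrm{Aut}(b)$. Each $u\in\mathsf U_f$ has a unique lift to $\widetilde{\mathcal O}$ that fixes the lifts $\tilde f$ of $f$.

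A *module* is a functor $\mathcal M$ from $\widetilde{\mathcal O}$ to $R$-modules on which $\Lambda^\times$ acts by scalars. We call it *residual* if every $\mathcal M(\tilde f)$ is an isomorphism from $\mathcal M(a)$ onto $\mathcal M(b)^{\mathsf U_f}$. Depth zero representations are known to be of this form [W]: the objects are the facets, the extension is trivial, and the maps are Harish-Chandra restrictions. The same holds in every depth.

**Theorem B.** *For each $\Theta$ there is a pair $(\mathcal O_\Theta,\widetilde{\mathcal O}_\Theta)$, independent of $R$, such that $\mathfrak R_\Theta(G,R)$ is equivalent to the category of its residual modules. The category $\mathcal O_\Theta$ has finitely many objects up to isomorphism, and its sets of arrows are finite modulo the centre of $G$. Its automorphism groups are subgroups of groups $G_x/K_{x,0}$, and the $\mathsf U_f$ are finite $p$-groups.*

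**1.5.** The depth of $\Theta$ is unbounded, but it leaves almost no trace in $\mathcal O_\Theta$. This gives an analogue of Donovan's conjecture on blocks of finite groups.

**Theorem C.** *For given $G$, there are only finitely many pairs $(\mathcal O_\Theta,\widetilde{\mathcal O}_\Theta)$ up to equivalence. For $R=\Lambda$, $\overline{\mathbb Z}_\ell$ or $\overline{\mathbb F}_\ell$, the blocks of $\mathfrak R(G,R)$ fall into finitely many classes under $R$-linear equivalence.*

In 6.2 we attach to $\Theta$ a finite graph $\Gamma_\Theta(R)$. Its vertices are blocks of twisted group algebras of finite groups, and its edges are given by Harish-Chandra restriction.

**Theorem D.** *Let $R$ be a $\Lambda$-subalgebra of $\mathbb C$, for instance $\Lambda$ or a copy of $\overline{\mathbb Z}_\ell$. The blocks of $\mathfrak R_\Theta(G,R)$ are in bijection with the connected components of $\Gamma_\Theta(R)$.*

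**1.6.** In the tame case, [DF] is more precise than Theorem B. We prove that the automorphism groups of $\mathcal O_\Theta$ have a Bruhat decomposition (3.4). We do not prove that $\mathcal O_\Theta$ comes from another reductive group, and we do not relate $\Theta$ to Langlands parameters. Simple data are defined recursively, and we give no explicit list of them.

**1.7.** Chapter 2 concerns the lifts $\kappa_x(\mathfrak d)$. The lifting lemma of 2.2 is due to Dat [D1, §2]; see also Crisp, Meir and Onn [CMO]. We observe that having invariants under a unipotent radical propagates along geodesics. This takes the place of the Lie algebra computations of explicit constructions.

Chapter 3 proves Theorem A. The level is lowered step by step, as in the refinement of strata by Bushnell and Kutzko [BK], and the first step is the choice of an unrefined minimal $K$-type of Moy and Prasad [MP1].

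Chapter 4 proves Theorem B, adapting the coefficient systems of Meyer and Solleveld [MS] and Wang [W]. Chapter 5 proves the first part of Theorem C. Chapter 6 proves Theorem D, by an argument modelled on the depth zero case [Mo, MP2]. It then completes Theorem C, and ends with twisted spaces.

**1.8.** We use the following conventions.

For a profinite group $K$, $\mathrm{Irr}(K)$ is the set of its irreducible smooth complex representations. For $\kappa\in\mathrm{Irr}(K)$, $e_\kappa$ is the associated central idempotent, and $e_K$ is that of the trivial representation. We say that $\rho$ *contains* $\kappa$ if $\kappa$ is a constituent of a restriction of $\rho$. For $K\subset G$ and $g\in G$, $g\kappa$ is the representation $k\mapsto\kappa(g^{-1}kg)$ of $gKg^{-1}$.

Irreducible representations $\kappa,\kappa'$ of compact open subgroups $K,K'$ *meet* if $e_\kappa e_{\kappa'}\ne0$. By Mackey theory, this means that they have a common constituent on $K\cap K'$.

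Suppose $K$ is pro-$p$. Then $\kappa$ is monomial, and we use the same letter for its model over $\Lambda$. The group algebra over $\Lambda$ of a finite $p$-group is a product of matrix algebras. Hence $e_\kappa$ is defined over $\Lambda$, and $e_\kappa V=\kappa\otimes_\Lambda\mathrm{Hom}_K(\kappa,V)$ for $V$ in $\mathfrak R(G,R)$. We say that $\kappa$ *occurs* in $V$ if $e_\kappa V\neq0$. In that case, every irreducible representation contained in $\kappa$ also occurs.

## 2. Lifting along a flat

In this chapter all representations are complex, and levels are real numbers $\geq0$.

### 2.1. The building (reminders)

We give $X$ an invariant CAT(0) metric. For $x\in X$, let $G_x$ be its stabilizer and $G_x^\circ$ its parahoric subgroup. For a subgroup $H\subset G$, put $H_{x,r}=H\cap K_{x,r}$.

In an apartment containing $x$, the group $K_{x,r}$ is generated by the affine root groups $U_\psi$ with $\psi(x)>r$ and by a subgroup of the minimal Levi that depends only on $r$. The following facts are standard; see [BT, 6.4, 7.1, 7.4], [MP2] and [KP, 13.2].

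**(a)** The $K_{x,r}$ are open pro-$p$ groups, decreasing to $\{1\}$, and $gK_{x,r}g^{-1}=K_{gx,r}$. If $(y,t)$ is close to $(x,r)$, then $K_{x,r}\subset K_{y,t}$. In particular $K_{x,0}$ fixes a neighbourhood of $x$. Given $t<r$, we have $K_{y,r}\subset K_{x,t}$ for $y$ close to $x$. Given $t>r$ close to $r$, we have $K_{y,t}=K_{x,r}$ for $y$ close to $x$.

**(b)** Let $M$ be a Levi subgroup with split centre $A_M$. Put $\mathfrak a_M=(X_*(A_M)/X_*(A_G))\otimes\mathbb R$. The union $X_M$ of the apartments of $M$ is the product of $\mathfrak a_M$ with the reduced building of $M$.

A *flat* is a pair $(M,E)$ with $E=x+\mathfrak a_M$ and $x\in X_M$. The lattice $\Xi_M=\{\lambda(\varpi):\lambda\in X_*(A_M)\}$ acts cocompactly on $E$ by translations. The groups $M_{x,r}$ and $M\cap G_x^\circ$ are independent of $x\in E$.

Let $P=MU$ and $\bar P=M\bar U$ be opposite parabolic subgroups. The product map
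$$\bar U_{x,r}\times M_{x,r}\times U_{x,r}\longrightarrow K_{x,r}$$
is bijective, and the same holds inside any Levi subgroup containing $M$. The *chamber* of $P$ is the cone in $\mathfrak a_M$ where the roots of $U$ are positive. If $y-x$ lies in its closure, then
$$U_{x,r}\subset U_{y,r},\qquad \bar U_{y,r}\subset\bar U_{x,r}.$$
For $\xi$ in the open chamber, the groups $U_{x+t\xi,r}$ exhaust $U$.

**(c)** The hyperplanes $\psi=r$, for $\psi$ an affine root not constant on $E$, cut $E$ into *$r$-facets*. The span of an $r$-facet is a flat $(L,D)$ with $L\supset M$. A point of an open $r$-facet is *$r$-generic* in $E$.

If $x$ is $r$-generic, then $U_{y,t}=U_{x,r}$ for $y\in X_M$ close to $x$ and $t$ close to $r$. If $x$ is $0$-generic, then
$$U\cap G_x=U_{x,0},\qquad G_x^\circ=\bar U_{x,0}\,(M\cap G_x^\circ)\,U_{x,0}.$$
A $0$-facet $c$ of $E$ lies in a facet of $X$. For $x\in c$, the group $G_x^\circ$ fixes $\bar c$ pointwise, and we put $K_c=K_{x,0}$.

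**(d)** Let $\xi$ lie in the open chamber of $P$. Let $\gamma$ be a geodesic line with $\gamma(t)=x+t\xi$ for $t\le0$. Then there is $u\in\bar U\cap G_x$ such that $\gamma(t)=u(x+t\xi)$ for all $t$.

Indeed, the stabilizer of $\gamma(+\infty)$ is opposite to $\bar P$, so it equals $uPu^{-1}$ with $u\in\bar U$. The line $u^{-1}\gamma$ is parallel to $x+\mathbb R\xi$, and agrees with it for $t\ll0$.

### 2.2. Groups with an Iwahori decomposition

Let $K$ be a profinite group with closed subgroups $K^-,K^0,K^+$. Assume that $K^0$ normalizes $K^\pm$, and that $K^-\times K^0\times K^+\to K$ is bijective.

**Lemma 1.**

1. *Let $\kappa\in\mathrm{Irr}(K)$ have non-zero invariants under $K^+$ and under $K^-$. These two spaces of invariants are irreducible under $K^0$, and $e_{K^+}$, $e_{K^-}$ induce isomorphisms between them.*
2. *For $\sigma\in\mathrm{Irr}(K^0)$, there is a unique such $\kappa$ whose invariants are isomorphic to $\sigma$. We call it the lift of $\sigma$.*
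3. *Let $K'\subset K$ be an open subgroup with a compatible decomposition, and let $\sigma'\in\mathrm{Irr}(K'^0)$ be contained in $\sigma$. Then the lift $\kappa'$ of $\sigma'$ is contained in $\kappa$. More precisely, $e_{\kappa'}$ is non-zero on $\kappa^{K^-}$.*

*Proof.* (1) Let $W\subset\kappa^{K^+}$ be irreducible under $K^0$. The $K^-$-translates of $W$ span $\kappa$, so $\kappa^{K^-}=e_{K^-}W$. This space is therefore irreducible and isomorphic to $W$. Now exchange the signs.

(2) By Mackey's formula,
$$\mathrm{Hom}_K\big(\mathrm{Ind}_{K^0K^+}^K\sigma,\ \mathrm{Ind}_{K^0K^-}^K\sigma\big)=\mathrm{End}_{K^0}(\sigma)=\mathbb C.$$
So the two induced representations have exactly one common constituent.

(3) Let $W\subset\kappa^{K^-}$ be a copy of $\sigma'$. By (1), $e_{K^+}$ is injective on $W$, hence so is $e_{K'^+}$. Thus $W$ has a non-zero projection to some constituent of $\kappa|_{K'}$ that has $K'^+$-invariants. The $K'^-$-invariants of this constituent contain $\sigma'$, so it is $\kappa'$. □

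**Lemma 2.** *Let $x\in X_M$. Lifting from $M_{x,r}$ to $K_{x,r}$ does not depend on $P$. For a Levi subgroup $L\supset M$, it is the composite of lifting to $L_{x,r}$ and lifting from $L_{x,r}$ to $K_{x,r}$.*

*Proof.* Suppose $P\subset Q=LN$. Then $U_{x,r}=(U\cap L)_{x,r}N_{x,r}$, and likewise for $\bar U$. So lifting along $P$ is lifting along $P\cap L$, followed by lifting along $Q$.

Lifting is unchanged when a parabolic subgroup is replaced by its opposite. Two parabolic subgroups with adjacent chambers lie in a common $Q$, and their intersections with $L$ are opposite. They therefore give the same lift. Any two chambers are joined by a sequence of adjacent ones. □

### 2.3. Data and their lifts

A *datum of level $r$* is a triple $\mathfrak d=(M,E,\sigma)$, where $(M,E)$ is a flat and $\sigma\in\mathrm{Irr}(M_{x,r})$ for $x\in E$. We write $\kappa_x=\kappa_x(\mathfrak d)$ for the lift of $\sigma$ to $K_{x,r}$. For $L\supset M$, we write $\sigma_x^L$ for its lift to $L_{x,r}$. The group $G$ acts on data, and $\Xi_M$ fixes $\mathfrak d$.

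**Lemma 1.** *Let $x,y\in E$, with $y-x$ in the closed chamber of $P$. Suppose that $\kappa\in\mathrm{Irr}(K_{x,r})$ meets $\kappa'\in\mathrm{Irr}(K_{y,r})$. If the $\bar U_{x,r}$-invariants of $\kappa$ contain $\sigma$, so do the $\bar U_{y,r}$-invariants of $\kappa'$.*

*Proof.* Let $W$ be a copy of $\sigma$ in the $\bar U_{x,r}$-invariants of $\kappa$. Then $\kappa$ is spanned by the translates of $W$ under $U_{x,r}$, a subgroup of $K_{x,r}\cap K_{y,r}$. So a non-zero $(K_{x,r}\cap K_{y,r})$-map $\kappa\to\kappa'$ is non-zero on $W$. This map is equivariant under $M_{y,r}\bar U_{y,r}$. □

**Lemma 2.** *Let $x,y\in E$ and $z\in[x,y]$. The only $\mu\in\mathrm{Irr}(K_{z,r})$ that can meet both $\kappa_x$ and $\kappa_y$ is $\kappa_z$. Consequently*
$$e_{\kappa_x}e_{\kappa_y}=e_{\kappa_x}e_{\kappa_z}e_{\kappa_y}.$$

*Proof.* Apply Lemma 1 at $x$ with $P$, and at $y$ with $\bar P$. The invariants of $\mu$ under $\bar U_{z,r}$ and under $U_{z,r}$ both contain $\sigma$, so $\mu=\kappa_z$. For the formula, insert $\sum_\mu e_\mu$ between the two factors. □

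**Lemma 3.** *For $i=1,2$, let $\mathfrak d_i=(M_i,E_i,\sigma_i)$ be a datum of level $r$, let $x_i\in E_i$, and put $\kappa_i=\kappa_{x_i}(\mathfrak d_i)$. Suppose that $x_1\ne x_2$ and that $\kappa_1$ meets $\kappa_2$. Suppose also that $[x_1,x_2]$ starts from each $x_i$ inside $E_i$, in a direction lying in an open chamber of $\mathfrak a_{M_i}$. Then there are $u_i\in G_{x_i}$ such that*
$$u_i\kappa_i=\kappa_i,\qquad u_1\mathfrak d_1=u_2\mathfrak d_2 .$$
*Each $u_i$ lies in the unipotent radical of a parabolic subgroup with Levi factor $M_i$.*

*Proof.* Prolong the segment beyond each $x_i$ inside $E_i$. We get a geodesic line $\gamma$. Let $\bar P$ and $P$ be the stabilizers of its ends on the sides of $x_1$ and $x_2$. Put $M=P\cap\bar P$ and $E=\gamma+\mathfrak a_M$. By 2.1(d), there are $u_1\in\bar U\cap G_{x_1}$ and $u_2\in U\cap G_{x_2}$ with $u_i(M_i,E_i)=(M,E)$.

Conjugation by $u_1$ is trivial on $\bar P_{x_1,r}/\bar U_{x_1,r}$. So the $\bar U_{x_1,r}$-invariants of $\kappa_1$ afford the representation $u_1\sigma_1$ of $M_{x_1,r}$. Likewise, the $U_{x_2,r}$-invariants of $\kappa_2$ afford $u_2\sigma_2$.

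By Lemma 1, each $\kappa_i$ has invariants containing $u_1\sigma_1$ on the side of $\bar U$, and invariants containing $u_2\sigma_2$ on the side of $U$. By Lemma 1 of 2.2, we get $u_1\sigma_1=u_2\sigma_2$, and $\kappa_i$ is the lift of this representation at $x_i$. That lift is $u_i\kappa_i$. □

## 3. Simple data

### 3.1. Definition

Let $\mathfrak b=(M,E,\sigma)$ be a datum of level $r>0$. A datum $\mathfrak d=(L,D,\tau)$ of level $s<r$ is a *successor* of $\mathfrak b$ if $M\subset L$, $D\subset E$, and the following conditions hold for $x\in D$.

- **(S1)** $\tau$ contains $\sigma_x^L$.
- **(S2)** If $z\in E\smallsetminus D$ is close enough to $x$, no conjugate of $\tau$ under $L\cap G_x^\circ$ contains $\sigma_z^L$.

Translation by $\mathfrak a_L$ shows that these conditions do not depend on $x$. When $D=E$, condition (S2) is empty. By 2.2, condition (S1) implies that $\kappa_x(\mathfrak d)$ contains $\kappa_x(\mathfrak b)$.

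A datum is *initial* if $E$ is an apartment and $\sigma$ is trivial. A datum is *simple* if it ends a finite chain that begins with an initial datum, and in which each term is a successor of the previous one. Conjugates of simple data are simple.

**Remark.** Any level $t\in\,]s,r[$ can be inserted between $\mathfrak b$ and $\mathfrak d$. Take a constituent of $\tau|_{L_{x,t}}$ that contains $\sigma_x^L$. A chain can also be extended upwards by an initial datum. So two simple data of the same level are the ends of two chains with the same sequence of levels. ■

### 3.2. Intertwining

**Theorem.** *Let $\mathfrak d_1,\mathfrak d_2$ be simple data of the same level. Let $x_i$ be a point of the flat of $\mathfrak d_i$, and $c_i$ an open $0$-facet of that flat with $x_i\in\bar c_i$. Suppose that the lifts $\kappa_i=\kappa_{x_i}(\mathfrak d_i)$ meet. Then there are $u_i\in K_{c_i}$ such that*
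$$u_i\kappa_i=\kappa_i,\qquad u_1\mathfrak d_1=u_2\mathfrak d_2 .$$

In particular $u_i\in G_{x_i}^\circ$. So $\kappa_1$ and $\kappa_2$ are lifts of one datum, whose flat contains $x_1$ and $x_2$.

*Proof.* We use induction on the length of two chains with the same levels.

If the $\mathfrak d_i$ are initial, the $c_i$ are alcoves. They lie in a common apartment, and $K_{c_i}$ acts transitively on the apartments containing $c_i$. This settles the first case.

Now let $\mathfrak d_i=(L_i,D_i,\tau_i)$, of level $s$, be a successor of $\mathfrak b_i$, of level $r$. The theorem holds for all conjugates of $\mathfrak b_1$ and $\mathfrak b_2$.

Choose $t\in\,]s,r[$ close to $s$. Then choose a non-empty open set $\Omega_i\subset c_i$ near $x_i$, made of points $r$-generic in $D_i$, such that $K_{y,t}=K_{x_i,s}$ for $y\in\Omega_i$. We may view $\mathfrak d_i$ as a datum of level $t$, whose lift at every point of $\Omega_i$ is $\kappa_i$. The main point is the following.

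$(*)$ *If $y_1\in\Omega_1$ and $y_2\in\Omega_2$ are distinct, then $[y_1,y_2]$ starts from each $y_i$ inside $D_i$.*

By symmetry we treat $y=y_1$. Write $\mathfrak d_1=(L,D,\tau)$ and $\mathfrak b_1=(M,E,\sigma)$. Fix a parabolic subgroup $Q=LN$, and $t'\in\,]t,r[$ so close to $r$ that $N_{y,t'}=N_{y,r}$.

By (S1) and Clifford's theorem, $\kappa_i$ restricts to $K_{y_i,r}$ as a sum of $K_{y_i,t}$-conjugates of $\kappa_{y_i}(\mathfrak b_i)$. So there are such conjugates $\mu_i$ with
$$e_{\kappa_1}e_{\mu_1}e_{\mu_2}\neq0.$$
By induction, there is $k\in G_y^\circ$ such that $kE$ contains $y_1$ and $y_2$, and $\mu_i=\kappa_{y_i}(k\mathfrak b_1)$.

Let $z\in E$ be such that $kz\neq y$ is a point of the segment. Take it so close to $y$ that $K_{z,r}\subset K_{y,t'}$ and $N_{z,r}=N_{y,t'}$, and that $K_{y,0}$ fixes $z$. Put $\mu=\kappa_z(\mathfrak b_1)$. By Lemma 2 of 2.3, we may insert $e_{k\mu}$ between $e_{\mu_1}$ and $e_{\mu_2}$. Since $e_{\mu_1}$ commutes with $e_{\kappa_1}$, it follows that $\kappa_1$ contains $k\mu$.

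Let $\tau'$ be a constituent of $\tau|_{L_{y,t'}}$, and $\kappa'$ its lift to $K_{y,t'}$. The constituents of $\kappa_1|_{K_{y,t'}}$ are conjugates of $\kappa'$. Hence $\kappa'$ contains $k'\mu$ for some $k'\in G_y^\circ$. Since $y$ is $0$-generic in $D$, we can write
$$k'=\bar n\,l\,n,\qquad \bar n\in\bar N_{y,0},\quad l\in L\cap G_y^\circ,\quad n\in N_{y,0}.$$
Thus $\kappa''=\bar n^{-1}\kappa'$ contains $ln\mu$.

Conjugation by $\bar n$ is trivial on $\bar Q_{y,t'}/\bar N_{y,t'}$, so the $\bar N_{y,t'}$-invariants of $\kappa''$ afford $\tau'$. Likewise, as $n$ fixes $z$, the $N_{y,t'}$-invariants of $ln\mu$ afford $l\sigma_z^L$. So $\kappa''$ has non-zero invariants on both sides. By Lemma 1 of 2.2, its $N_{y,t'}$-invariants also afford $\tau'$. Therefore $\tau'$ contains $l\sigma_z^L$.

Condition (S2) now gives $z\in D$. But $k$ fixes the points of $D$ near $y$, so $kz=z\in D$. This proves $(*)$.

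Choose an apartment containing $c_1$ and $c_2$. By $(*)$, the two sets have the same affine span in it.

If this span is a point, then $L_i=G$ and $x_1=x_2$. Hence $\kappa_1=\kappa_2$ and $\mathfrak d_1=\mathfrak d_2$.

Otherwise, choose $y_i\in\Omega_i$ such that $y_2-y_1$ is killed by no root that is non-constant on the span. Lemma 3 of 2.3 applies at level $t$. The elements $u_i$ it provides lie in $K_{c_i}$, by 2.1(c). □

### 3.3. Exhaustion

We say that a datum *occurs* in a representation if one of its lifts does.

**Proposition.** *In every non-zero $V\in\mathfrak R(G,R)$, some simple datum of level $0$ occurs.*

*Proof.* An initial datum of large level occurs in $V$. Among the simple data that occur, choose one whose flat $(M,E)$ has minimal dimension. Consider this datum together with those of its successors that have the same flat and occur in $V$. Let $r$ be the infimum of their levels.

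The infimum is attained. Indeed, take such data of levels $r_n\to r$, whose lifts at points $x_n\in E$ occur in $V$. Translating by $\Xi_M$ and passing to a subsequence, we may assume that $x_n\to x$. We may also assume that $M_{x,r_n}=M_{x,r}$ and that the representation of this group is constant, since it has only finitely many possibilities. For large $n$ we have $K_{x,r}\subset K_{x_n,r_n}$. By Lemma 1(3) of 2.2, the lift at $x_n$ contains the lift at $x$ of level $r$, which therefore occurs.

Let $\mathfrak b=(M,E,\sigma)$ be the resulting datum of level $r$, and suppose $r>0$. Among the $x\in E$ such that $\kappa_x$ occurs, choose one whose $r$-facet has maximal dimension. Let $(L,D)$ be the span of this facet, and let $Q=LN$ be a parabolic subgroup. For $t<r$ close to $r$,
$$K_{x,t}=\bar N_{x,r}\,L_{x,t}\,N_{x,r}.$$

Choose $\rho\in\mathrm{Irr}(K_{x,t})$ containing $\kappa_x$ and occurring in $V$. As $\kappa_x$ is the lift of $\sigma_x^L$, the representation $\rho$ has invariants under $N_{x,r}$ and under $\bar N_{x,r}$. So $\rho$ is the lift of some $\tau\in\mathrm{Irr}(L_{x,t})$ containing $\sigma_x^L$.

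Suppose that $l\tau$ contains $\sigma_z^L$, with $l\in L\cap G_x^\circ$ and $z\in E\smallsetminus D$ close to $x$. Then $l\rho$ contains $\kappa_z$, so $\kappa_z$ occurs in $V$. But the $r$-facet of $z$ has larger dimension than that of $x$, which is impossible.

Hence $(L,D,\tau)$ is a successor of $\mathfrak b$ of level $t$, and it occurs in $V$. By minimality of the dimension, $D=E$. This contradicts the definition of $r$. □

### 3.4. Proof of Theorem A

For $V\in\mathfrak R(G,R)$, let $V_\Theta$ be the subrepresentation generated by the $e_\kappa V$, where $\kappa$ runs over the lifts of the data in $\Theta$.

Let $\kappa'$ be a lift belonging to $\Theta'\ne\Theta$. By the theorem of 3.2, $e_{\kappa'}ge_\kappa=0$ for all $g\in G$. So $e_{\kappa'}V_\Theta=0$.

It follows that no simple datum of level $0$ occurs in $V_\Theta\cap\sum_{\Theta'\neq\Theta}V_{\Theta'}$. None occurs in $V/\sum_\Theta V_\Theta$ either. By 3.3 both are zero, so $V=\bigoplus V_\Theta$. This decomposition is functorial, which proves Theorem A. □

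Let $G_{\mathfrak d}$ be the stabilizer of $\mathfrak d$ in $G$. Applying the theorem of 3.2 to $\mathfrak d$ and $g\mathfrak d$ gives the following.

**Corollary.** *Let $\mathfrak d$ be simple, $c$ an open $0$-facet of its flat, and $x\in\bar c$. Let $S$ be the stabilizer of $\kappa_x$ in $G_x$. If $\kappa_x$ meets $g\kappa_x$, then $g\in(S\cap K_c)\,G_{\mathfrak d}\,(S\cap K_c)$. In particular, we have the Bruhat decomposition*
$$S=(S\cap K_c)\,(G_x\cap G_{\mathfrak d})\,(S\cap K_c).$$

## 4. The residual category

From now on we fix an endo-parameter $\Theta$ and a datum $\mathfrak d=(M,E,\sigma)$ in it. The level is $0$, and we drop it from the notation: $K_x=K_{x,0}$, $U_x=U_{x,0}$, and so on.

### 4.1. A system of idempotents

In an apartment containing it, $E$ is defined by at most $\dim X$ equations $\psi_i=m_i$. In every apartment, draw the hyperplanes $\psi=0$ and $\psi=\pm m_i$, for all affine roots $\psi$. This gives a $G$-invariant subdivision of the facets of $X$, whose pieces we call *cells*. Each $gE$ is a union of cells.

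For a cell $C$ and $x\in C$, put $K_C=K_x$. Let $\Theta_C=\Theta_x$ be the set of the $\kappa_x(g\mathfrak d)$, for all $g$ with $x\in gE$. It is independent of $x\in C$. It is finite, because $\Xi_M$ has finitely many orbits on the cells of $E$. Put
$$e_C=e_x=\sum_{\kappa\in\Theta_C}e_\kappa .$$
For $C\subset E$, we write $\kappa_C$ for the lift of $\mathfrak d$ at the points of $C$.

**Lemma.**

1. *Let $C'\subset\bar C$ and $\kappa\in\Theta_C$. The restriction of $\kappa$ to $K_{C'}$ is multiplicity free, and its constituents form one $K_C$-orbit in $\Theta_{C'}$. In particular $e_Ce_{C'}=e_{C'}e_C=e_C$.*
2. *For $z\in[x,y]$, we have $e_xe_ze_y=e_xe_y$.*

*Proof.* (1) We may assume that $C\subset E$ and $\kappa=\kappa_C$. Take $x'\in C'$, a nearby point $x\in C$, and $P$ with $x-x'$ in its closed chamber. Then $\bar U_x=\bar U_{x'}$.

The representation $\kappa_C$ contains $\kappa_{C'}$, and the $\bar U_x$-invariants of both afford $\sigma$. So the multiplicity is one. Since $K_{C'}$ is normal in $K_C$, Clifford's theorem gives the rest.

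(2) Let $\kappa\in\Theta_x$ and $\kappa'\in\Theta_y$. If they meet, they are lifts of a single datum by 3.2. Lemma 2 of 2.3 then gives $e_\kappa e_ze_{\kappa'}=e_\kappa e_{\kappa'}$. If they do not meet, both sides vanish, because $K_z\subset K_xK_y$ by 2.1(b). □

### 4.2. Coefficient systems

A *$\Theta$-system* is a smooth $G$-equivariant family of $R$-modules $\mathcal V_C$, indexed by the cells, with transitive maps $\mathcal V_C\to\mathcal V_{C'}$ for $C'\subset\bar C$. We require that $\mathcal V_C=e_C\mathcal V_C$, and that each map be an isomorphism onto $e_C\mathcal V_{C'}$. For $x\in C$, put $\mathcal V_x=\mathcal V_C$.

**Proposition.** *The functor $V\mapsto(e_CV)_C$ is an equivalence from $\mathfrak R_\Theta(G,R)$ to the category of $\Theta$-systems.*

*Proof.* The functor is exact and kills no non-zero object. Its left adjoint is $\mathcal V\mapsto V=\varinjlim\mathcal V_C$. So it suffices to show that $\mathcal V_x\to e_xV$ is bijective.

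By cocompactness, there is $\eta>0$ such that the cells meeting any given ball of radius $\eta$ have a common face $C'$. For $x,y$ in such a ball, let $j_{x,y}:\mathcal V_y\to\mathcal V_x$ be multiplication by $e_x$ inside $\mathcal V_{C'}$. It does not depend on $C'$. An identity between products of idempotents attached to points of one ball holds on $\mathcal V_{C'}$. It therefore gives an identity between the maps $j$.

For arbitrary $x,y$, take a fine subdivision $x=y_0,\dots,y_n=y$ of $[x,y]$, and put
$$\phi_{x,y}=j_{y_0,y_1}\circ\cdots\circ j_{y_{n-1},y_n}:\ \mathcal V_y\to\mathcal V_x .$$
By the lemma of 4.1, this map is independent of the subdivision. The same lemma shows that, for $v\in\mathcal V_y$, the image of $\phi_{x,y}v$ in $V$ is $e_x$ times the image of $v$. Hence $\mathcal V_x\to e_xV$ is surjective.

For injectivity, we show that $\phi_{x,y}$ restricts to $\phi_{x,z}$ on $\mathcal V_z$ when $z$ is close to $y$. Work in an apartment containing $x$, $y$ and $z$. Take the $y_k$ equally spaced, and put
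$$z_k=y_k+\tfrac kn(z-y).$$
If $z$ is close enough to $y$, the cell of $y_k+h(z-y)$ is independent of $h\in\,]0,1]$, and has $y_k$ in its closure. So, for $0<k<n$, the midpoint of $[y_{k-1},z_{k+1}]$ lies in the cell of $z_k$. Using also $e_{z_{k+1}}=e_{y_{k+1}}e_{z_{k+1}}$, we obtain
$$e_{y_{k-1}}e_{y_k}e_{z_{k+1}}=e_{y_{k-1}}e_{z_{k+1}}=e_{y_{k-1}}e_{z_k}e_{z_{k+1}}.$$
Start from the sequence $y_0,\dots,y_{n-1},z_n$, and replace $y_k$ by $z_k$ for $k=n-1,\dots,1$ in turn. The composite of the maps $j$ is unchanged at each step, which proves the claim.

Thus $\phi_{x,y}$ depends only on the cell of $y$, and is compatible with the face maps. We obtain a map $V\to\mathcal V_x$ that is the identity on $\mathcal V_x$. □

### 4.3. Proof of Theorem B

The objects of $\mathcal O_\Theta$ are the pairs $(C,\kappa)$ with $\kappa\in\Theta_C$. An arrow $(C,\kappa)\to(C',\kappa')$ is a coset $gK_C$ such that $C'\subset\overline{gC}$ and $g\kappa$ contains $\kappa'$. As $K_{C'}\subset K_{gC}$, the product of $G$ induces a composition law.

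An arrow of $\widetilde{\mathcal O}_\Theta$ is a pair $(g,T)$, where $T$ generates the $\Lambda$-module $\mathrm{Hom}_{K_{C'}}(\kappa',g\kappa)$. This module is free of rank one, by 4.1 and because $\Lambda$ is a Bézout ring. We identify $(g,T)$ with $(gk,\kappa(k)^{-1}T)$ for $k\in K_C$, and compose by
$$(g',T')(g,T)=(g'g,\,TT').$$
Generators are split embeddings, so $TT'$ is again a generator. We obtain a central extension of $\mathcal O_\Theta$ by $\Lambda^\times$.

The stated properties of $\mathcal O_\Theta$ are clear from the definition. For the automorphism groups, take for $x$ the barycentre of $C$. For $f=gK_C$ we have
$$\mathsf U_f=\mathrm{Stab}_{K_{gC}}(\kappa')/K_{C'}.$$

Let $\mathcal V$ be an equivariant family with transitive face maps and with $\mathcal V_C=e_C\mathcal V_C$. It defines a module by
$$\mathcal M(C,\kappa)=\mathrm{Hom}_{K_C}(\kappa,\mathcal V_C),\qquad \mathcal M(g,T)\varphi=g\circ\varphi\circ T .$$
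Conversely, a module $\mathcal M$ defines such a family by
$$\mathcal V_C=\bigoplus_{\kappa\in\Theta_C}\kappa\otimes\mathcal M(C,\kappa).$$
An element $g\in G$ acts by $T^{-1}\otimes\mathcal M(g,T)$, for any invertible arrow $(g,T)$ starting at $(C,\kappa)$. The face map sends $T(w)\otimes m$ to $w\otimes\mathcal M(1,T)m$; here we use the decomposition of $\kappa|_{K_{C'}}$ given in 4.1. These constructions are mutually inverse.

It remains to compare the conditions on the face maps. Let $f=K_C$ be an arrow $(C,\kappa)\to(C',\kappa')$, and let $S$ be the stabilizer of $\kappa'$ in $K_C$. By multiplicity one, $S$ acts on the copy of $\kappa'$ in $\kappa$, and $\kappa$ is induced from this representation of $S$. This action is the one given by the lifts of $\mathsf U_f$ defined in 1.4. Frobenius reciprocity gives
$$\mathrm{Hom}_{K_C}(\kappa,\mathcal V_{C'})=\mathcal M(C',\kappa')^{\mathsf U_f}.$$
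Every arrow is a composite of such an $f$ with an isomorphism. So $\mathcal V$ is a $\Theta$-system exactly when $\mathcal M$ is residual. We conclude by 4.2. □

## 5. Finiteness

Write $\mathcal O=\mathcal O_\Theta$. Let $\mathcal T$ be the subcategory with objects the $(C,\kappa_C)$ for $C\subset E$, and arrows the $\lambda K_C$ with $\lambda\in\Xi_M$.

The central lattice $\Xi_G$ acts freely on the arrows of both categories. The quotients $\bar{\mathcal T}$ and $\bar{\mathcal O}$ are equivalent to finite categories. In each of them, an arrow is invertible exactly when its source and target have the same dimension.

### 5.1. Two lemmas

**Lemma 1.** *The map $H_2(\bar{\mathcal T},\mathbb Z)\to H_2(\bar{\mathcal O},\mathbb Z)$ has finite cokernel.*

*Proof.* Consider a finite category whose endomorphisms are invertible, and filter its nerve by the number of non-invertible arrows. We get a spectral sequence with
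$$E^1_{n,q}=\bigoplus H_q(\mathrm{Aut}(\mathbf c),\mathbb Q),$$
where $\mathbf c$ runs over the isomorphism classes of chains of $n$ non-invertible arrows (see [Sl]). Only the row $q=0$ is non-zero. So the rational homology is that of a complex with these classes as a basis.

For $\bar{\mathcal T}$, the classes are the $\Xi_M$-orbits of flags of cells in $E$. We show that for $\bar{\mathcal O}$ they are the $G_{\mathfrak d}$-orbits.

A chain in $\mathcal O$ is isomorphic to a chain $(C_0,\kappa_0)\to\cdots\to(C_n,\kappa_n)$ whose arrows are all represented by $1$. After conjugation, $C_0\subset E$ and $\kappa_0=\kappa_{C_0}$. By 4.1, conjugating the rest of the chain successively by elements of $K_{C_0},K_{C_1},\dots$ gives $\kappa_i=\kappa_{C_i}$ for all $i$.

Suppose that two such chains, with flags $(C_i)$ and $(C_i')$, are isomorphic. Then some $g\in G$ carries the first flag to the second, and $\kappa_{C_0}$ to $\kappa_{C_0'}$. By 3.2, there are $u_1,u_2$ fixing $\bar C_0'$ pointwise such that $u_1^{-1}u_2g\in G_{\mathfrak d}$. So the flags are $G_{\mathfrak d}$-conjugate. The converse is clear.

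The group $G_{\mathfrak d}$ acts on $E$ through a discrete group, in which $\Xi_M/\Xi_G$ is normal of finite index. So the complex for $\bar{\mathcal O}$ is the complex of coinvariants of the one for $\bar{\mathcal T}$ under a finite group. Hence the map is surjective on rational homology. Since $H_2(\bar{\mathcal O},\mathbb Z)$ is finitely generated, the lemma follows. □

**Lemma 2.** *The extension $\widetilde{\mathcal O}_\Theta$ is inflated from an extension of $\bar{\mathcal O}$ that splits over $\bar{\mathcal T}$.*

*Proof.* The arrows $(\lambda,\mathrm{id})$, for $\lambda\in\Xi_G$, are central in $\widetilde{\mathcal O}_\Theta$. The quotient by them is the required extension of $\bar{\mathcal O}$.

The group $\Lambda^\times$ is divisible, hence a direct factor of $\mathbb C^\times$. So it suffices to split the extension over $\mathbb C$.

Fix $P=MU$. For each cell $C\subset E$, identify the $(\bar U\cap K_C)$-coinvariants of $\kappa_C$ with $\sigma$. An element $\lambda\in\Xi_M$ normalizes $\bar U$ and centralizes $M$. So an arrow $(\lambda,T)$ induces on coinvariants an endomorphism of $\sigma$, which is a scalar $\chi(\lambda,T)$. This scalar is non-zero, by Lemma 1(3) of 2.2 and passage to adjoints.

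The function $\chi$ is multiplicative and $\Xi_G$-invariant. The arrows with $\chi=1$ give the splitting. □

### 5.2. Finiteness of the residual categories

We prove the first assertion of Theorem C. Fix an apartment and an alcove in it. Each $\Theta$ contains a datum whose flat lies in this apartment and meets the closed alcove. This leaves finitely many possibilities for $M$.

There is therefore a bounded set $\mathcal B$, independent of $\Theta$, such that every cell of $E$ has a $\Xi_M$-translate meeting $\mathcal B$. The number of hyperplanes of 4.1 that meet $\mathcal B$ is bounded independently of the constants $m_i$. So $\mathcal O$ is equivalent to its full subcategory on a bounded number of objects $(C,\kappa_C)$, where $C$ meets $\mathcal B$.

In this subcategory, the groups $K_C$ belong to a fixed finite set. The arrows form $\Xi_G$-stable sets of cosets $gK_C$, with $g$ in a fixed set that is compact modulo $\Xi_G$. Hence there are finitely many possibilities for $\mathcal O$, together with its $\Xi_G$-action and its subcategory $\mathcal T$.

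Fix one possibility. As $\Lambda^\times$ is divisible, central extensions of $\bar{\mathcal O}$ are classified by
$$H^2(\bar{\mathcal O},\Lambda^\times)=\mathrm{Hom}\big(H_2(\bar{\mathcal O},\mathbb Z),\Lambda^\times\big).$$
By Lemma 2, the class of our extension factors through the cokernel in Lemma 1. That cokernel is finite, so it has finitely many characters. □

## 6. Blocks

For a cell $C$, let $J_C$ be the maximal compact subgroup of the pointwise fixer of $C$.

### 6.1. Complex representations of $J_C$

**Proposition.** *Let $\rho\in\mathrm{Irr}(J_C)$ contain an element of $\Theta_C$. Then the compactly induced representation $\mathrm{ind}_{J_C}^G\rho$ lies in a single Bernstein block.*

*Proof.* Suppose that $e_{C''}\rho\ne0$ for some cell $C''\neq C$ with $C\subset\bar C''$. Then $\mathrm{ind}\,\rho$ is a direct summand of a representation of the same kind attached to $C''$. So we may assume that there is no such $C''$. We may also assume that $C\subset E$ and that $\rho$ contains $\kappa_C$.

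Let $(L,D)$ be the span of $C$. Fix $x\in C$ and a parabolic subgroup $Q=LN$. Put $J=L\cap J_C$; this group fixes $D$ pointwise. For $y$ a $0$-generic point of $D$, put
$$J_y=JK_y=\bar N_y\,J\,N_y .$$
Then $J_x=J_C$.

Since $\rho$ contains $\kappa_x$, it is the lift of some $\tau\in\mathrm{Irr}(J)$ containing $\sigma_x^L$. Let $\rho_y$ be the lift of $\tau$ to $J_y$. Its restriction to $K_y$ consists of $J$-conjugates of $\kappa_y$. By our assumption and Lemma 1(3) of 2.2, $\tau$ contains no $\sigma_z^L$ with $z\in E\smallsetminus D$ close to $D$.

*Step 1. If $\mu\in\Theta_w$ meets $\rho_y$, then $(w,\mu)=k(w',\kappa_{w'})$ with $k\in J_y$ and $w'\in D$.*

After conjugating by $J$, we may assume that $e_\mu e_{\kappa_y}e_{\rho_y}\ne0$. By 3.2, $(w,\mu)=k(w',\kappa_{w'})$ with $w'\in E$ and $k\in G_y^\circ\subset J_y$ stabilizing $\kappa_y$.

Suppose $w'\notin D$, and take $z\in\,]y,w']$ close to $y$. By Lemma 2 of 2.3, $\rho_y$ contains $k\kappa_z$, hence also $\kappa_z$. Taking $N_y$-invariants, we find that $\tau$ contains $\sigma_z^L$. This is excluded.

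*Step 2. The representation $\mathrm{ind}_J^L\tau$ lies in a single Bernstein block of $L$.*

Suppose that $l\in L$ intertwines $\tau$. Take a common constituent of $\tau$ and $l\tau$, and lift it to $J_x\cap lJ_xl^{-1}$. The lift is contained in $\rho_x$ and in $l\rho_x$.

By Step 1, $lx\in kD$ for some $k\in J_x$. So the segment $[x,lx]$, if it is not a point, starts inside $D$. It lies in $X_L$, so $lx\in D$ by the product structure of $X_L$.

The endomorphism algebra of $\mathrm{ind}_J^L\tau$ is therefore a twisted group algebra of a subgroup of the lattice $\mathrm{Stab}_L(D)/J$. It has no zero divisors, so $\mathrm{ind}_J^L\tau$ is indecomposable.

*Step 3. If a smooth representation $\pi$ contains $\rho$, its Jacquet module along $N$ contains $\tau$.*

Let $v\neq0$ be a $\rho_x$-isotypic vector fixed by $\bar N_x$. It is $\tau$-isotypic. Follow a ray from $x$ in $D$, with direction in the open chamber of $Q$, that crosses only $0$-facets of codimension at most $1$. We must show that $e_{N_y}v\ne0$ for all generic $y$ on the ray.

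The vector $v'=e_{\rho_y}v$ is $\rho_y$-isotypic, is fixed by $\bar N_y$, and satisfies $e_{N_y}v'=e_{N_y}v$. So it suffices to cross one wall. We take $x$ and $y$ on its two sides, very close to the crossing point $w$, and suppose that $e_{N_y}v=0$.

First, $e_{\kappa_y}$ kills $J_xv=N_xJv$. Indeed, $N_x\subset K_y$ commutes with $e_{\kappa_y}$. For $l\in J$, the vector $e_{\kappa_y}lv$ is fixed by $\bar N_y$ and killed by $e_{N_y}$. It is therefore zero, by Lemma 1(1) of 2.2.

Next, let $u\in N_y\smallsetminus N_x$. We claim that $e_{u^{-1}\kappa_x}v=0$. If not, Step 1 gives
$$(u^{-1}x,\ u^{-1}\kappa_x)=k(y',\kappa_{y'}),\qquad k\in J_x,\quad y'\in D.$$
Both $u$ and $k$ fix $w$, so $y'$ is as close to $w$ as $x$ is.

If $y'$ lay in the closure of the $0$-facet of $x$, then $ky'=y'$ and $uy'=x$. As $u$ preserves types, this would give $y'=x$, and so $u\in N\cap G_x=N_x$. Hence $y'$ lies in the $0$-facet of $y$. But then $e_{u^{-1}\kappa_x}v=ke_{\kappa_y}k^{-1}v=0$, which proves the claim.

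So $e_{\kappa_x}uv=0$ for $u\in N_y\smallsetminus N_x$, and
$$0=e_{\kappa_x}e_{N_y}v=[N_y:N_x]^{-1}\,e_{N_x}e_{\kappa_x}v .$$
By Lemma 1(1) of 2.2, $e_{\kappa_x}v=0$. The same holds for $lv$, for every $l\in J$. Therefore $v=0$, a contradiction.

*Conclusion.* Let $\pi$ be irreducible and contain $\rho$. By Steps 2 and 3, its Jacquet module has an irreducible quotient in a fixed Bernstein block of $L$. By Frobenius reciprocity, $\pi$ lies in a fixed Bernstein block of $G$. Every non-zero direct summand of $\mathrm{ind}\,\rho$ is finitely generated, so has such a $\pi$ as a quotient. The proposition follows. □

### 6.2. Proof of Theorems D and C

Let $a=(C,\kappa)$ be an object of $\mathcal O_\Theta$. Let $B_a$ be the group algebra over $R$ of the finite group $\mathrm{Stab}_{J_C}(\kappa)/K_C$, twisted by $\widetilde{\mathcal O}_\Theta$.

The vertices of $\Gamma_\Theta(R)$ are the pairs $(a,\beta)$. Here $a$ runs over a set of representatives of the isomorphism classes of objects, and $\beta$ over the primitive central idempotents of $B_a$. We join $(a,\beta)$ to $(b,\beta')$ if $\beta'\tilde f\beta\ne0$ for some arrow $f:a\to b$. The product is taken in the twisted algebra of the category.

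Put $I_a=\mathrm{ind}_{K_C}^G(\kappa\otimes_\Lambda R)$. The module attached to $V$ by Theorem B is $a\mapsto\mathrm{Hom}_G(I_a,V)$, and each $\tilde f$ acts through a map $I_b\to I_a$. Distinct arrows give maps supported on distinct double cosets, so these maps are linearly independent. In particular, $B_a$ is identified with the opposite of the algebra of endomorphisms of $I_a$ supported on $J_C$.

A union of connected components of $\Gamma_\Theta(R)$ amounts to a family of central idempotents $\varepsilon_a\in B_a$ such that $\varepsilon_b\tilde f=\tilde f\varepsilon_a$ for all $f$. Such a family defines a central idempotent of $\mathfrak R_\Theta(G,R)$. It is recovered from the action of this idempotent on the $I_a$.

Conversely, let $R\subset\mathbb C$, and let $\varepsilon$ be a central idempotent of $\mathfrak R_\Theta(G,R)$. Over $\mathbb C$, the representation $I_a$ is a direct sum of representations $\mathrm{ind}_{J_C}^G\rho$. By 6.1, $\varepsilon$ acts on each summand by $0$ or $1$.

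So the endomorphism of $I_a$ defined by $\varepsilon$ is supported on $J_C$, and is an element $\varepsilon_a$ of $B_a$. Since $\varepsilon$ commutes with all morphisms, the $\varepsilon_a$ form a family of the above kind. The $I_a$ generate the category, so this family determines $\varepsilon$. This proves Theorem D. □

By Theorem B and 5.2, the categories $\mathfrak R_\Theta(G,R)$ fall into finitely many equivalence classes. To finish the proof of Theorem C, we check that each of them has finitely many blocks.

For $\Lambda$ and $\overline{\mathbb Z}_\ell$, this follows from Theorem D. For $\overline{\mathbb F}_\ell$, the sum of the $I_a$ is a finitely generated projective generator. By [DHKM, Theorem 1.1], the Hecke algebra of a compact open subgroup is a finite module over its centre, and this centre is finitely generated. So the endomorphism ring of the generator is noetherian, and has finitely many central idempotents. □

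### 6.3. Twisted spaces

Let $\theta$ be an $F$-automorphism of the algebraic group, and $\omega:G\to R^\times$ a smooth character, where $R$ is an integral domain. The definition of simple data is invariant under $\theta$.

The character $\omega$ is trivial on unipotent radicals, and on pro-$p$ subgroups it takes values in $\mu_{p^\infty}(\Lambda)$. So twisting by $\omega$ commutes with lifting, and preserves (S1) and (S2). The twist of an initial datum is a successor of an initial datum of large level. Hence $\Theta\mapsto\omega^{-1}\Theta^\theta$ is a permutation of the set of endo-parameters.

By Theorem A, the category of $\omega$-representations of the twisted space $G\theta$, in the sense of [Le], is the product of factors indexed by the orbits of this permutation. If the underlying representation of $G$ is irreducible, its endo-parameter is a fixed point.

## References

[Be] J. Bernstein, *Le « centre » de Bernstein* (rédigé par P. Deligne), in Représentations des groupes réductifs sur un corps local, Hermann, 1984.

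[BK] C. Bushnell, P. Kutzko, *The admissible dual of GL(N) via compact open subgroups*, Ann. of Math. Studies 129, 1993.

[BT] F. Bruhat, J. Tits, *Groupes réductifs sur un corps local I*, Publ. Math. IHÉS 41 (1972).

[Ch] G. Chinello, *Blocks of the category of smooth ℓ-modular representations of GL(n,F) and its inner forms: reduction to level 0*, Algebra Number Theory 12 (2018).

[CMO] T. Crisp, E. Meir, U. Onn, *A variant of Harish-Chandra functors*, arXiv:1607.04486.

[D1] J.-F. Dat, *Finitude pour les représentations lisses de groupes p-adiques*, J. Inst. Math. Jussieu 8 (2009).

[D2] J.-F. Dat, *A functoriality property for blocks of p-adic linear groups*, Contemp. Math. 691 (2017).

[DF] J.-F. Dat, J. Fintzen, *Parametrization and reduction to depth zero of $\overline{\mathbb Z}[1/p]$-blocks of tame p-adic groups*, arXiv:2602.12333.

[DHKM] J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, *Finiteness for Hecke algebras of p-adic groups*, J. Amer. Math. Soc. 37 (2024).

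[DL] J.-F. Dat, T. Lanard, *Depth zero representations over $\overline{\mathbb Z}[1/p]$*, preprint, 2022.

[H] D. Helm, *The Bernstein center of the category of smooth $W(k)[\mathrm{GL}_n(F)]$-modules*, Forum Math. Sigma 4 (2016).

[HKSS] D. Helm, R. Kurinczuk, D. Skodlerack, S. Stevens, *Block decompositions for p-adic classical groups and their inner forms*, preprint, 2024.

[KP] T. Kaletha, G. Prasad, *Bruhat–Tits theory: a new approach*, Cambridge Univ. Press, 2023.

[KSS] R. Kurinczuk, D. Skodlerack, S. Stevens, *Endo-parameters for p-adic classical groups*, Invent. Math. 223 (2021).

[La] T. Lanard, *Sur les ℓ-blocs de niveau zéro des groupes p-adiques*, Compos. Math. 154 (2018).

[Le] B. Lemaire, *Caractères tordus des représentations admissibles*, arXiv:1007.3576.

[Mo] L. Morris, *Level zero G-types*, Compos. Math. 118 (1999).

[MP1] A. Moy, G. Prasad, *Unrefined minimal K-types for p-adic groups*, Invent. Math. 116 (1994).

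[MP2] A. Moy, G. Prasad, *Jacquet functors and unrefined minimal K-types*, Comment. Math. Helv. 71 (1996).

[MS] R. Meyer, M. Solleveld, *Resolutions for representations of reductive p-adic groups via their buildings*, J. reine angew. Math. 647 (2010).

[Sl] J. Słomińska, *Homotopy colimits on E-I-categories*, Lecture Notes in Math. 1474 (1991).

[SS] V. Sécherre, S. Stevens, *Block decomposition of the category of ℓ-modular smooth representations of $\mathrm{GL}_n(F)$ and its inner forms*, Ann. Sci. ÉNS 49 (2016).

[V1] M.-F. Vignéras, *Représentations ℓ-modulaires d'un groupe réductif p-adique avec ℓ ≠ p*, Progr. Math. 137, 1996.

[V2] M.-F. Vignéras, *Induced R-representations of p-adic reductive groups*, Selecta Math. 4 (1998).

[W] H. Wang, *L'espace symétrique de Drinfeld et correspondance de Langlands locale II*, Math. Ann. 369 (2017).
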